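\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\be}{\mathbf{e}}

\title{The bead model and the Gaussian limit of convex random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The positions of the beads in Boutillier's model form a random surface whose potential is convex but completely degenerate: it is a hard wall and nothing else. We show that the large scale behavior of such surfaces depends neither on exact solvability nor on any regularity of the potential. For every convex nearest neighbor potential, every slope and every dimension $d\ge2$, we prove that the gradients satisfy a variance bound of Brascamp--Lieb type, that the surface converges to a Gaussian free field, and that its Langevin dynamics converges to the stochastic heat equation. In particular, uniform real Lipschitz functions on $\ZZ^d$ are localized for $d\ge3$, and the dynamical bead model has the scaling limit conjectured by Cannizzaro, Giles and Toninelli.
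\end{abstract}

\section{Introduction and presentation of the model}

A configuration of the bead model \cite{Bou} is a set of points on the threads $\ZZ\times\RR$ that interlace from one thread to the next. Label the beads by $\ZZ^2$, bead $(i,j)$ lying on thread $i-j$. Interlacing then says that the ordinate $\phi(i,j)$ increases with $i$ and with $j$, so a locally uniform measure on bead configurations is a random surface. Boutillier noted that it belongs to the class studied by Sheffield \cite{She}, and went on to describe it by determinants. The determinants are special to beads. The goal of this paper is to find the scaling limit of the whole class.

Let $d\ge2$. We consider functions $\phi\colon\ZZ^d\to\RR$ up to an additive constant. The gradient along an edge $e=(x,x+\be_i)$ is $\eta_e=\nabla_e\phi=\phi(x+\be_i)-\phi(x)$. This edge carries a potential $V_e=V_i\colon\RR\to(-\infty,+\infty]$, on which we impose only the following conditions:
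\begin{itemize}
\item $V_i$ is convex and lower semicontinuous, and $V_i(s)\to\infty$ as $|s|\to\infty$;
\item the interior $I_i=I_e$ of $\{V_i<\infty\}$ is not empty.
\end{itemize}
A finite endpoint $b$ of $I_i$ with $V_i(b)<\infty$ is called a \emph{hard wall}. For beads, $V_i(s)=s$ on $[0,\infty)$ and $V_i=\infty$ elsewhere; the linear term has no effect on the conditional laws below. Other examples are $|s|^p$ for $p\ge1$, and the \emph{hammock} potential, equal to $0$ on $[-1,1]$ and to $\infty$ elsewhere, which gives uniform Lipschitz functions.

The \emph{exterior} of a finite set $\Lambda$ is the restriction of $\phi$ to $\Lambda^c$, up to a constant. We write $\E_\Lambda$ for the conditional expectation given the exterior. A \emph{pure phase} is a probability measure $\mu$ with two properties:
\begin{itemize}
\item given the exterior of $\Lambda$, the heights in $\Lambda$ have a density proportional to $e^{-U}$, where $U=\sum_{e\cap\Lambda\neq\emptyset}V_e(\eta_e)$;
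\item $\mu$ is translation invariant and tail trivial: an event that is determined by the exterior of every $\Lambda$ has probability $0$ or $1$.
\end{itemize}
Its slope is $u=(\E\,\eta_{(0,\be_i)})_i$. Pure phases exist for all slopes by the following result.

\medskip\noindent\textbf{Sheffield's theorem} (\cite[Chapters 6 and 8]{She}, in particular Theorem 8.6.3). \emph{For $u\in\prod_iI_i$, exactly one ergodic Gibbs measure $\mu_u$ minimizes the specific free energy among invariant measures of slope $u$. It is tail trivial.}\medskip

The \emph{Langevin dynamics} in $\Lambda$, with frozen exterior, is the reversible diffusion with Dirichlet form $\cD(G)=\frac12\E\sum_{x\in\Lambda}|\partial_xG|^2$, where $\partial_x=\partial/\partial\phi(x)$. Formally $d\phi(x)=-\frac12\partial_xU\,dt+dW_x$, with normal reflection at the hard walls. For $f\in C_c^\infty(\RR^d;\RR^d)$, put
\[
F_\eps(f)=\eps^{d/2}\sum_{x,i}f_i(\eps x)\,(\eta_{(x,x+\be_i)}-u_i).
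\]

\begin{thm}\label{main}
Let $\mu$ be a pure phase. There are a constant $C$ and a positive definite matrix $a$ with the following properties.
\begin{enumerate}
\item[(i)] For all finitely supported $(f_e)$, $\ \Var\sum_ef_e\eta_e\le C\sum_ef_e^2$.
\item[(ii)] As $\eps\to0$, $F_\eps(f)$ converges, with all its moments, to a centered Gaussian variable of variance
\[
Q(f)=\sup_{g\in C_c^\infty}\int\big(2f\cdot\nabla g-\nabla g\cdot a\nabla g\big).
\]
In other words, the surface converges to the Gaussian free field $\Phi$ with covariance $(-\dv a\nabla)^{-1}$.
\item[(iii)] Let $\Lambda_\eps$ be finite sets that eventually contain the ball of radius $K/\eps$, for each $K$. Run the Langevin dynamics in $\Lambda_\eps$ from $\mu$, or from a fixed law absolutely continuous with respect to $\mu$. The values of the $F_\eps(f)$ at times $t/\eps^2$ converge, in finite dimensional distributions, to $\langle\nabla\Phi_t,f\rangle$, where $\Phi_t$ is the stationary solution of
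\[
\partial_t\Phi=\tfrac12\dv(a\nabla\Phi)+\dot W
\]
and $\dot W$ is a space-time white noise.
\end{enumerate}
\end{thm}

The sets $\Lambda_\eps$ may be arbitrarily large, so (iii) also holds for any infinite volume limit of the dynamics. Taking for $(f_e)$ a unit flow in (i), we see that $\Var(\phi(x)-\phi(0))$ is at most $C\log(2+|x|)$ if $d=2$, and is bounded if $d\ge3$.

When $V''\ge c>0$, statement (i) is the Brascamp--Lieb inequality \cite{BL}. When moreover $V''\le C$, statement (ii) is due to Naddaf and Spencer \cite{NS} and (iii) to Giacomin, Olla and Spohn \cite{GOS}; see \cite{AW} for quantitative results and \cite{AT} for unbounded $V''$. What happens for other potentials, the hammock among them, was asked by Brascamp, Lieb and Lebowitz \cite{BLL}. Mi\l o\'s and Peled \cite{MiP} proved that the hammock surface is delocalized in dimension two. Upper bounds on the variance at slope zero were obtained for several classes of degenerate potentials in \cite{MaP,Dar,Sel}. To our knowledge none of (i)--(iii) was known for general convex potentials. For beads, (iii) was recently conjectured by Cannizzaro, Giles and Toninelli \cite{CGT}, who constructed the dynamics and computed its diffusivity. We prove their conjecture, with the predicted coefficients, in Theorem \ref{beads}.

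As in \cite{NS,GOS}, we start from the Helffer--Sj\"ostrand representation \cite{HS}, in which $V''(\eta_e)$ acts as a conductance. For beads this conductance vanishes almost surely and is infinite at the wall. Our main estimate, Proposition \ref{coercive}, shows that every edge conducts nevertheless, because the surface can move until nearby edges reach their walls. It rests on a Peierls bound, valid at every slope, which we derive from log-concavity in Section \ref{s:dom}. Section \ref{s:HS} sets up the representation for singular potentials, and Section \ref{s:coer} proves (i). Sections \ref{s:gff} and \ref{s:dyn} prove (ii) and (iii) by constructing a corrector, in the spirit of Kipnis and Varadhan \cite{KV}. Section \ref{s:beads} returns to the bead model.

Throughout, $\mu$ is a pure phase, and constants may depend on it. Being tail trivial, $\mu$ is mixing.

\section{Log-concavity and rare configurations of gradients}\label{s:dom}

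\subsection{The law of the gradients on a forest}

A \emph{forest} is a finite set of edges that contains no cycle.

\begin{lem}\label{lc}
For a forest $S$, the vector $\eta_S=(\eta_e)_{e\in S}$ has a log-concave density $\varrho_S$. The function $w_S(s)=\varrho_S(s)\exp\sum_{e\in S}V_e(s_e)$ is also log-concave on $\prod I_e$. Every finite linear combination of gradients has a log-concave law.
\end{lem}

\begin{proof}
By Pr\'ekopa's theorem, all this is true conditionally on the exterior of a large box. By tail triviality and the backward martingale theorem, the conditional laws converge weakly to those of $\mu$, almost surely, as the box grows. The law of $\eta_S$ has a density, being an average of the conditional laws. Weak convergence of log-concave densities implies convergence almost everywhere \cite{CS}, so all the statements pass to the limit.
\end{proof}

In particular, all moments of a centered linear statistic are bounded in terms of its variance. Write $\varrho_e$ for the density of $\eta_e$, extended by continuity to the finite endpoints $b$ of $I_e$. With $V'$ the right derivative, set
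\[
\Psi_e(s)=\E\big[V_e(s)-V_e(\eta_e)-V_e'(\eta_e)(s-\eta_e)\big]+\sum_b\varrho_e(b)\,|s-b|\ \ge0 .
\]
The next lemma refines the classical bound on a log-concave density by its entropy \cite{BM}.

\begin{lem}\label{dens}
For every forest $S$, $\ \varrho_S(s)\le C^{|S|}\exp\big(-\sum_{e\in S}\Psi_e(s_e)\big)$.
\end{lem}

\begin{proof}
Let $n=|S|$, $X=\eta_S$ and $H=-\E\log\varrho_S(X)$. We first show that $H\ge-Cn$. Root each tree of $S$, and let $\Lambda$ be the set of the other vertices. Given the exterior of $\Lambda$, the map $\phi|_\Lambda\mapsto X$ is affine with determinant $\pm1$. Conditioning reduces entropy, so the chain rule gives $H\ge nH_0$, where $H_0$ is the conditional entropy of $\phi(0)$ given all other heights.

Let $\delta_e$ be the largest $t\le1$ such that $V_e\le V_e(\eta_e)+1$ on $[\eta_e-t,\eta_e+t]$. The conditional density of $\phi(0)$, at its actual value, is at most $e^{2d}/\min_{e\ni0}\delta_e$. So $H_0>-\infty$ will follow from $\PP(\delta_e<t)\le Ct$. Fix $s_0$ in the interior of the support of $\varrho_e$. If $t$ is small and $V_e(s+t)>V_e(s)+1$, then $s>s_0$ by convexity. There $w_e(s+t)\le e^{Ct}w_e(s)$, and hence $\varrho_e(s+t)\le\varrho_e(s)/2$. The set of such $s$ thus has probability at most $2\int|\varrho_e(s+t)-\varrho_e(s)|\,ds\le Ct$. The case of $s-t$ is symmetric.

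Now fix $s$ with $\varrho_S(s)>0$, and let $X^t=X+t(s-X)$. Since $w_S$ is log-concave,
\[
\log\frac{\varrho_S(X^t)}{\varrho_S(X)}\ge t\log\frac{\varrho_S(s)}{\varrho_S(X)}+\sum_e\big[(1-t)V_e(X_e)+tV_e(s_e)-V_e(X_e^t)\big],
\]
and each bracket is nonnegative. A change of variables gives
\[
(1-t)^n\,\E\frac{\varrho_S(X^t)}{\varrho_S(X)}\le\PP\big(X_e\in s_e+(1-t)(I_e-s_e)\ \ \forall e\big)=1-t\sum_{e,b}\varrho_e(b)|s_e-b|+o(t).
\]
The expansion uses that the two-dimensional marginals have bounded densities. Apply Jensen's inequality, divide by $t$, and let $t\to0$ using Fatou's lemma. This yields $\log\varrho_S(s)\le n-H-\sum_e\Psi_e(s_e)$.
\end{proof}

\subsection{Moving one gradient}

If $z,z'$ are neighbors, the \emph{slack} from $z$ to $z'$ is the amount, possibly infinite, by which $\phi(z')-\phi(z)$ can be raised before the gradient leaves its interval. The slack of an oriented path is the sum of the slacks of its steps. By Lemma \ref{dens}, a given self-avoiding path with $k$ edges satisfies
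\begin{equation}\label{slack}
\PP(\text{slack}\le m)\le(Cm)^k/k!\,.
\end{equation}

\begin{lem}\label{move}
Let $e=(x,x')$ be an edge inside a finite set $\Lambda$, and let $s\in\overline{I_e}$. Suppose that every self-avoiding path between $\{x,x'\}$ and $\Lambda^c$ has slack greater than $|s-\eta_e|$ in both orientations. Then there is $\phi'$, equal to $\phi$ outside $\Lambda$, with $\nabla_e\phi'=s$ and $\nabla_{e'}\phi'\in I_{e'}$ for all $e'\ne e$.
\end{lem}

\begin{proof}
This is a system of difference constraints on $\phi'-\phi$. Identify $\Lambda^c$ to a point, give the two orientations of $e$ the weights $\pm(s-\eta_e)$, and weight all other steps by their slack. The system is solvable if every simple oriented cycle, other than $e$ followed back and forth, has positive weight. This is clear for cycles that avoid $e$, and it is the hypothesis for cycles through $e$ and $\Lambda^c$. In the remaining case, $e$ is closed up by a lattice path. That path consists of one step parallel to $e$ and at least one pair of opposite steps. The weight of the cycle is then at least the length of one of the intervals $I_j$.
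\end{proof}

\begin{prop}\label{dom}
For every forest $S$, $\ \varrho_S(s)\le\prod_{e\in S}Ce^{-c|s_e|}$.
\end{prop}

\begin{proof}
By \eqref{slack}, for each $s$ the hypothesis of Lemma \ref{move} holds with positive probability in a large box. Hence $\eta_e$ has full support in $I_e$, and $\varrho_e(b)>0$ at every hard wall $b$. It suffices to show that $\Psi_e(s)\ge c|s|-C$. Suppose that $I_e$ is unbounded above. If $V_e$ is not affine on $I_e$, choose $s_1<s_2$ in $I_e$ with $V_e'(s_1)<V_e'(s_2)$. The event $\{\eta_e<s_1\}$ then contributes at least $c(s-s_2)$ to $\Psi_e(s)$ for $s\ge s_2$. If $V_e$ is affine on $I_e$, the lower endpoint of $I_e$ is a hard wall, and the second term of $\Psi_e$ grows linearly. The case $s\to-\infty$ is the same.
\end{proof}

\section{The Helffer--Sj\"ostrand representation for a singular potential}\label{s:HS}

Fix a finite set $\Lambda$ and its exterior. The heights in $\Lambda$ range over the open polyhedron $\Omega\subset\RR^\Lambda$ on which $\eta_e\in I_e$ for all $e$. Write $D=(\partial_y)_{y\in\Lambda}$. A function $h$ is \emph{regular in $\Lambda$} if $h\in H^1_{\rm loc}(\Omega)$ and $\E_\Lambda|Dh|^2<\infty$ for almost every exterior. By \cite{KLS,Bob}, log-concavity gives the Poincar\'e inequality
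\begin{equation}\label{poinc}
\Var_\Lambda h\le\Pi_\Lambda\,\E_\Lambda|Dh|^2,\qquad\Pi_\Lambda=1+C\sum_{x\in\Lambda}\Var_\Lambda\phi(x).
\end{equation}
For a box of radius $R$, we have $\|\Pi_\Lambda\|_p\le C_pR^{d+2}$ for all $p<\infty$.

A regular function has traces on the hyperplanes $\{\eta_e=s\}$, and on the faces of $\Omega$ given by hard walls. For an edge $e$ meeting $\Lambda$, define
\[
\cV^\Lambda_e(h)=\int_{I_e}V_e''(ds)\int_{\{\eta_e=s\}}h^2\cdot(\text{conditional density}),
\]
provided the trace of $h$ vanishes on the hard walls of $e$. Otherwise put $\cV_e^\Lambda(h)=\infty$. For a smooth potential this is $\E_\Lambda[V_e''(\eta_e)h^2]$. The mean $\cV_e(h)=\E\cV_e^\Lambda(h)$ does not depend on $\Lambda$. It can be computed on the \emph{fibers} along which only the height of one endpoint of $e$ varies. It is convex in $h$, increasing in $|h|$, and lower semicontinuous under $H^1$ convergence on fibers.

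A \emph{field} on $\Lambda$ is a family $v=(v_x)_{x\in\Lambda}$ of regular functions, extended by $v_x=0$ outside $\Lambda$. Its conditional energy and its energy are
\[
\cE^\Lambda(v)=\sum_{x\in\Lambda}\E_\Lambda|Dv_x|^2+\sum_e\cV_e^\Lambda(\nabla_ev),\qquad\cE(v)=\E\,\cE^\Lambda(v).
\]

\begin{lem}\label{poisson}
Let $F=\sum f_e\eta_e$ be a finite sum. There is a field $v$ on $\Lambda$ such that
\[
\cE(v)\le\E\Var_\Lambda F=\sum_ef_e\,\E\nabla_ev,\qquad\E_\Lambda|v|^2\le\Pi_\Lambda\Var_\Lambda F.
\]
\end{lem}

\begin{proof}
Fix the exterior. Let $V^n$ be the inf-convolution of $V$ with $n|\cdot|$, mollified at scale $n^{-2}$, plus $s^2/n$. These potentials are smooth, have second derivatives bounded above and below, and satisfy $V^n\ge c|s|-C$. The corresponding conditional laws converge to the true one, with all moments.

For the potentials $V^n$, let $G^n$ solve $-\Delta G^n+DU^n\cdot DG^n=F-\E_\Lambda F$, and put $v^n=DG^n$. Bochner's formula shows that the energy of $v^n$, the variance of $F$ and the mean of $DF\cdot v^n$ coincide \cite{HS}. Inequality \eqref{poinc} bounds the mean of $|v^n|^2$. So a subsequence converges weakly in $H^1_{\rm loc}(\Omega)$ to a field $v$, and the means of $DF\cdot v^n$ converge. The limit is the gradient of the weak solution of the Neumann problem, so it is unique and depends measurably on the exterior.

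On compact subsets of $\Omega$, the traces of $h^n=\nabla_ev^n$ on the hyperplanes $\{\eta_e=s\}$ converge in $L^2$, uniformly in $s$. Moreover $(V_e^n)''\to V_e''$ weakly on $I_e$. The energy is therefore lower semicontinuous, once the condition at the walls is checked.

Let $b$ be a lower hard wall of $e$, and consider a compact piece of the corresponding face on which the other constraints are strict. Over the interval $J=[b-1/n,b+\delta]$, the density is bounded below, uniformly in $n$ and in small $\delta$, while $(V_e^n)''(J)\to\infty$. So the trace of $h^n$ at some point of $J$ tends to zero in $L^2$. By the $H^1$ bound, the trace of $\nabla_ev$ at $b+\delta$ has norm $O(\sqrt\delta)$. Hence it vanishes at $b$.
\end{proof}

\begin{lem}\label{ibp}
For almost every exterior, every bounded field $v$ and every regular $G$ satisfy
\[
|\E_\Lambda[v\cdot DG]|^2\le\cE^\Lambda(v)\,\E_\Lambda G^2 .
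\]
Consequently, if $\cE(v)<\infty$, there is $\delta(v)\in L^2(\mu)$ with $\E\delta(v)^2\le\cE(v)$ and $\E[v\cdot DG]=\E[G\,\delta(v)]$ for all regular $G$ with $G,DG\in L^2(\mu)$.
\end{lem}

\begin{proof}
Fix the exterior and assume $\cE^\Lambda(v)<\infty$. For a bounded field $w$ with compact support in $\Omega$, put $\delta(w)=w\cdot DU-\dv w$. Integration by parts, after mollifying $w$ and $U$, gives $\E_\Lambda[w\cdot DG]=\E_\Lambda[G\delta(w)]$ and
\begin{equation}\label{boch}
\E_\Lambda\delta(w)^2=\E_\Lambda\tr(Dw\,Dw)+\sum_e\cV_e^\Lambda(\nabla_ew).
\end{equation}

Almost surely, the hyperplanes defining $\Omega$ are distinct. The set where two constraints are active thus has codimension at least two, and zero capacity. As $v$ is bounded, we may cut it off near this set and near infinity, with an arbitrarily small increase of energy. So we assume that $v$ has compact support in $\overline\Omega$, and that at most one constraint is active at each point of this support. Near a boundary point of the support, the density is then comparable to $e^{-V_e(\eta_e)}$ for a single edge $e$.

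We claim that there are smooth cutoffs $\zeta_e(\eta_e)\to1$, vanishing near the finite endpoints of $I_e$, such that
\begin{equation}\label{cut}
\E_\Lambda\big[(\nabla_ev)^2(\zeta_e'^2+|\zeta_e''|)\big]\to0 .
\end{equation}
This is checked on fibers, with $h=\nabla_ev$ and with the endpoint placed at $0$, on the left. At a hard wall, $h(0)=0$ gives $t^{-2}\int_0^th^2\le\int_0^th'^2$, so a cutoff at scale $t\to0$ works.

If instead $V(0+)=\infty$, let $P=-V'$, and let the cutoff rise across $J=[s,s']$, where $s'=s+1/P(s)$. On $J$, the potential varies by at most $1$, and the cost is at most $CP(s)e^{-V(s)}\sup_Jh^2$. There are two cases.
\begin{itemize}
\item Suppose $P(s')\le0.9P(s)$ along a sequence $s\to0$. Then $V''(J)\ge P(s)/10$, so the cost is at most $C\int_J(h'^2ds+h^2V''(ds))e^{-V}$. This tends to zero.
\item Otherwise $V(s)-V(s')>0.9$ for all small $s$, and each step $s\mapsto s'$ multiplies $Pe^{-V}$ by at least $0.9e^{0.9}>2$. The number of steps needed to reach a fixed point tends to infinity as $s\to0$. So $P(s)e^{-V(s)}\to0$, which suffices since $h$ is bounded.
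\end{itemize}
This proves \eqref{cut}.

Let $\zeta=\prod\zeta_e$, $w=\zeta v$ and $\psi=v\cdot D\zeta$. Then
\[
\tr(Dw\,Dw)=\zeta^2\tr(Dv\,Dv)+2w\cdot D\psi-2\zeta\,v\cdot(D^2\zeta)v+\psi^2 ,
\]
and $\E_\Lambda[w\cdot D\psi]=\E_\Lambda[\delta(w)\psi]$. By \eqref{cut}, $\psi\to0$ in $L^2$ and $v\cdot(D^2\zeta)v\to0$ in $L^1$. So \eqref{boch} gives $\limsup\E_\Lambda\delta(w)^2\le\cE^\Lambda(v)$, and the inequality follows. The last assertion is the Riesz representation theorem.
\end{proof}

\section{Effective conductances and the variance bound}\label{s:coer}

For an edge $e$ inside a box $B$, let $K_e(B)\in(0,\infty]$ be the best constant in
\begin{equation}\label{K}
\E_Bh^2\le K_e(B)\,N_e^B(h),\qquad N_e^B(h)=\E_B|Dh|^2+\cV_e^B(h),
\end{equation}
among functions $h$ regular in $B$. It depends on the exterior of $B$, and plays the part of a resistance. We will use the following consequence of \eqref{poinc}: if an event $A$ has conditional probability $p>0$, then
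\begin{equation}\label{spread}
\E_Bh^2\le\frac2p\,\E_B[h^2;A]+\frac3p\,\Pi_B\,\E_B|Dh|^2 .
\end{equation}
Let $B_R(e)$ be the cube of radius $R$ centered at the first endpoint of $e$.

\subsection{Good edges}

Given $r$ and $K_0$, call $e$ \emph{good} if $K_e(B_r(e))\le K_0$. Divide $\ZZ^d$ into blocks of side $r$. A block is \emph{bad} if some edge starting in it is not good.

\begin{lem}\label{blocks}
For every $\delta>0$ there are $r$ and $K_0$ such that any $k$ distinct blocks are all bad with probability at most $\delta^k$.
\end{lem}

\begin{proof}
If $V_e$ is not affine on $I_e$, fix $s_*\in I_e$ in the support of $V_e''$. Otherwise let $s_*$ be a hard wall. Suppose the hypothesis of Lemma \ref{move} holds for $s_*$ and $B=B_r(e)$. Near the configuration $\phi'$ there is a small cylinder $A$, parallel to a fiber, on which the conditional density is bounded below. Each fiber of $A$ either carries positive $V_e''$-mass or ends at the hard wall. The one-dimensional Sobolev inequality bounds $\E_B[h^2;A]$ by a multiple of $N^B_e(h)$. By \eqref{spread}, $K_e(B)<\infty$.

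A bad block therefore has one of three witnesses:
\begin{itemize}
\item an edge $e$ starting in the block, with $|\eta_e|>\sqrt r$;
\item a self-avoiding path with $r$ edges, issued from an endpoint of such an edge $e$, whose slack in one orientation is at most $\sqrt r+|s_*|$;
\item an edge $e$ starting in the block, with $K_0<K_e(B_r(e))<\infty$.
\end{itemize}
The third event depends only on the gradients along a spanning tree of the concentric cube of side $5r$. Give each witness its mass under the product measure $\prod Ce^{-c|s_e|}ds_e$. The first two kinds have total mass at most $Cr^d\big(e^{-c\sqrt r}+(C\sqrt r)^r/r!\big)$, which is small for large $r$. For fixed $r$, the mass of the third kind tends to zero as $K_0\to\infty$.

Among $k$ blocks, at least $5^{-d}k$ have disjoint concentric cubes. Their witnesses lie on a forest, so Proposition \ref{dom} concludes the proof.
\end{proof}

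We fix $r$ and $K_0$ corresponding to a small $\delta$, depending only on $d$.

\subsection{Strong edges}

Let $B=B_R(e)$ with $R$ large. Condition on an exterior of $B$ for which $\Pi_B\le R^{d+3}$. Call an edge $e'$ of $B$ \emph{strong} if $K_{e'}(B)\le R^\kappa$, where $\kappa$ is a large constant. If $B_r(e')\subset B$, averaging \eqref{K} gives $\E_B[h^2;e'\text{ good}]\le K_0N_{e'}^B(h)$. So by \eqref{spread}, such an edge is strong as soon as it is good with conditional probability at least $1/2$.

\begin{lem}\label{cuts}
If $\kappa$ is large enough, every nonempty set $\Lambda$ whose edge boundary $\partial\Lambda$ lies in $B$ has a strong edge in $\partial\Lambda$.
\end{lem}

\begin{proof}
Suppose not. For each $e'\in\partial\Lambda$, take $h_{e'}$ with $\E_Bh_{e'}^2=1$ and $N^B_{e'}(h_{e'})\le R^{-\kappa}$. By \eqref{poinc}, $\E_B\big|1-|h_{e'}|\big|\le2(\Pi_BR^{-\kappa})^{1/2}$. Hence $h=\min(1,\min_{e'}|h_{e'}|)$ satisfies $\E_Bh\ge1/2$. The field $v=h\mathbf 1_\Lambda$ on $B$ has conditional energy at most $(|\Lambda|+1)|\partial\Lambda|R^{-\kappa}$. Apply Lemma \ref{ibp} to $G=\sum_{x\in\Lambda}(\phi(x)-\E_B\phi(x))$. It gives
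\[
|\Lambda|^2/4\le(|\Lambda|+1)\,|\partial\Lambda|\,R^{-\kappa}\cdot|\Lambda|\,\Pi_B,
\]
which is false for large $\kappa$.
\end{proof}

A \emph{closed form} is a family $\xi=(\xi_e)$ of random variables whose oriented sum around every cycle is zero.

\begin{prop}\label{coercive}
There are random radii $R_e$, covariant under translations and with all moments finite, and weights $M_e=R_e^C$, such that every closed form $\xi$ regular in $B_L(e)$ satisfies
\[
\E\Big[\frac{\xi_e^2}{M_e};\,R_e\le L\Big]\le C\sum_{e'\subset B_L(e)}\frac{\E\sum_{y\in B_L(e)}(\partial_y\xi_{e'})^2+\cV_{e'}(\xi_{e'})}{(1+|e-e'|)^{d+1}} .
\]
\end{prop}

\begin{proof}
Let $G_R$ be the event that $\Pi_B\le R^{d+3}$ and that the endpoints of $e$ are joined in $B=B_R(e)$ by a path of strong edges. It depends only on the exterior of $B$. We show that $\PP(G_R^c)\le C_kR^{-k}$ for all $k$. This is clear for the condition on $\Pi_B$, so suppose that this condition holds and that $G_R$ fails.

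We use a parity argument, as in \cite{Tim}. Consider the edges of $B$ that leave the strong cluster of the first endpoint of $e$. None of them is strong, and $e$ is one of them. Say that two edges are adjacent if they lie on a common plaquette, and let $\Gamma$ be the component of $e$ in this set. Every plaquette of $B$ contains an even number of edges of $\Gamma$, and plaquettes generate the cycles of $B$. So $\Gamma$ is the set of edges between the two parts of a partition of $B$.

If $\Gamma$ stayed within distance $R/2$ of $e$, then the outer layer of $B$, which is connected, would lie in one part. The other part would contradict Lemma \ref{cuts}. Hence $\Gamma$ reaches distance $R/2$. It follows that there is a path of $k=\lfloor cR\rfloor$ distinct blocks, each touching the next and starting from the block of $e$, such that each block is bad with conditional probability at least $1/2$. With conditional probability at least $1/3$, a quarter of these blocks are bad. By Lemma \ref{blocks}, the probability that any such path has a quarter of its blocks bad is at most $(C\delta^{1/4})^k$. This proves the bound on $\PP(G_R^c)$.

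On $G_R$, write $\xi_e$ as a sum along a strong path and apply \eqref{K} to each term. This gives
\[
\E[\xi_e^2;G_R]\le CR^{\kappa+d}\sum_{e'\subset B}\E N_{e'}^B(\xi_{e'}).
\]
Let $R_e$ be the least large power of two for which $G_R$ occurs, and let $M_e=R_e^{\kappa+2d+1}$. Summing over $R$ gives the result.
\end{proof}

The \emph{local energy} of a field is $\en(x)=\E|Dv_x|^2+\sum_i\cV_{(x,x+\be_i)}(\nabla_{(x,x+\be_i)}v)$, so that $\cE(v)=\sum_x\en(x)$.

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $F=\sum f_e\eta_e$, and let $v$ be given by Lemma \ref{poisson} on $\Lambda=[-4L,4L]^d$. For $e$ in $[-L,L]^d$, Proposition \ref{coercive} gives
\begin{equation}\label{loc}
\E\big[(\nabla_ev)^2/M_e;\,R_e\le L\big]\le C\sum_x(1+|x-e|)^{-d-1}\en(x).
\end{equation}
Since $\E|v|^2$ grows at most polynomially in $L$, the remainder $\E[|\nabla_ev|;R_e>L]$ decays faster than any power of $L$. By the Cauchy--Schwarz inequality and $\E M_e<\infty$,
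\begin{equation}\label{mean}
\sum_{e\subset[-L,L]^d}(\E\nabla_ev)^2\le C\,\cE(v)+o(1)\qquad(L\to\infty).
\end{equation}
Now $\cE(v)\le\E\Var_\Lambda F=\sum f_e\E\nabla_ev$, and $\E\Var_\Lambda F\to\Var F$ by tail triviality. Hence $\Var F\le C(\sum f_e^2)^{1/2}(\Var F)^{1/2}$.
\end{proof}

\section{Construction of the matrix $a$ and convergence to the free field}\label{s:gff}

\subsection{Stationary fields}

Consider pairs $(\xi,A)$, where $\xi$ is a closed form that is regular in every finite set, and $A=(A_{x,y})$ satisfies
\[
\partial_y\xi_{(x,x')}=A_{x',y}-A_{x,y}.
\]
The model is $\xi=\nabla v$ and $A_{x,y}=\partial_yv_x$. Accordingly, the local energy of a pair is
\[
\en(x)=\sum_y\E A_{x,y}^2+\sum_i\cV_{(x,x+\be_i)}(\xi_{(x,x+\be_i)}).
\]
A \emph{stationary field} is a pair of finite local energy that commutes with translations. By Proposition \ref{coercive}, $\xi_e$ is then integrable, and the \emph{slope} $p=(\E\xi_{(0,\be_i)})_i$ satisfies $|p|^2\le C\en(0)$. Let $a(p)$ be the infimum of $\en(0)$ over stationary fields of slope $p$.

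\begin{lem}\label{compact}
Let $(\xi^n,A^n)$ be pairs for which regularity and the relation above hold on boxes increasing to $\ZZ^d$. Suppose that, for each $x$ and $e$, the local energies $\en^n(x)$ and the numbers $\E[(\xi_e^n)^2/M_e;R_e\le L_n]$ are bounded, where $L_n\to\infty$. Then a subsequence converges weakly to a pair $(\xi,A)$ such that $\en(x)\le\limsup\en^n(x)$ and $\E\xi_e=\lim\E[\xi^n_e;R_e\le L_n]$.
\end{lem}

\begin{proof}
Extract weak limits of $\xi^n_e\mathbf 1_{R_e\le L_n}$ in $L^2(\mu/M_e)$, and of $A^n_{x,\cdot}$ in $L^2(\mu;\ell^2)$. The means converge because $\E M_e<\infty$. By Mazur's lemma, suitable convex combinations converge strongly and almost surely. Along a further subsequence, they converge in $H^1_{\rm loc}$ for almost every exterior of each finite set, and up to the hard walls on fibers. The relations pass to the limit. The energy bound follows from convexity and Fatou's lemma.
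\end{proof}

To see that $a$ is finite, we need fields that move nearly blocked sites together. The following construction is modeled on those of Richthammer \cite{Ric} and of Mi\l o\'s and Peled \cite{MiP}. Let $t_e=\tau_i(\eta_e)$, where $\tau_i\in C_c^\infty(I_i;[0,1])$ equals $1$ on a large compact part of $I_i$. Let $L_x$ be the largest $k$ such that some self-avoiding path with $k$ edges from $x$ has $\sum t_e\le2k/3$. By Proposition \ref{dom}, $L_x$ has exponential tails if this compact part is large enough. For a deterministic function $\psi$ on $\ZZ^d$ with $|\nabla\psi|\le\lambda$, put
\[
\psi^\flat(x)=\min_{z,\ \pi\colon x\to z}\Big[\psi(z)+2\lambda\sum_{e\in\pi}t_e\Big].
\]
Paths with more than $L_x$ edges cannot achieve the minimum. Therefore
\begin{equation}\label{flat}
0\le\psi(x)-\psi^\flat(x)\le\lambda L_x,\qquad\sum_y(\partial_y\psi^\flat(x))^2\le C\lambda^2L_x,\qquad|\nabla_e\psi^\flat|\le2\lambda t_e .
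\end{equation}
Changing one height changes $\sum_\pi t_e$ by at most $2$. So along an entire fiber, minimizing paths have at most $L_x+12$ edges. The last bound in \eqref{flat} gives $\cV_e(\nabla_e\psi^\flat)\le C\lambda^2$.

Taking $\psi(x)=p\cdot x$ produces a stationary field of slope $p$ and finite energy. Thus $c|p|^2\le a(p)\le C|p|^2$. By Lemma \ref{compact}, there are minimizers $(\xi^k,A^k)$ for the slopes $\be_k$. They are orthogonal, for the energy, to all stationary fields of slope zero. So their linear combinations are minimizers too, and $a(p)=p\cdot ap$ for a positive definite matrix $a$.

\subsection{An upper bound on the limiting variance}

\begin{prop}\label{upper}
$\limsup_{\eps\to0}\Var F_\eps(f)\le Q(f)$.
\end{prop}

\begin{proof}
Take the field $v$ of Lemma \ref{poisson} for $F_\eps(f)$. Choose $L=L(\eps)\ge\eps^{-2}$ so large that $\E\Var_\Lambda F_\eps\ge\Var F_\eps-\eps$, and that the remainders in the proof of (i) are negligible. The energies $\cE(v)$ are bounded by (i).

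Let $p^\eps_i=\eps^{-d/2}\E\nabla_{(x,x+\be_i)}v$ on the cube $\eps x+[0,\eps)^d$ for $x\in[-L,L)^d$, and $p^\eps=0$ elsewhere. By \eqref{mean}, $p^\eps$ is bounded in $L^2$. Along a subsequence, $p^\eps$ converges weakly to a curl-free field $p$, and $\sum_x\en(x)\delta_{\eps x}$ converges vaguely to a measure $m$. Then
\[
m(\RR^d)\le\lim\Var F_\eps(f)=\int f\cdot p .
\]

Let $\theta\in C_c^\infty$ be a probability density. With $T_z$ the translation $(T_z\phi)(x)=\phi(x+z)$, define
\[
\xi^\eps_e=\eps^{d/2}\sum_z\theta(\eps z)\,(\nabla_{e+z}v)\circ T_{-z},\qquad A^\eps_{x,y}=\eps^{d/2}\sum_z\theta(\eps z)\,(\partial_{y+z}v_{x+z})\circ T_{-z}.
\]
By convexity, the local energy of this pair at any fixed site is at most $\int\theta\,dm+o(1)$. By \eqref{loc}, Lemma \ref{compact} applies. Translating the pair changes the weights $\theta(\eps z)$ by $O(\eps)$, so the limit is a stationary field. Its slope is $\int\theta p$. Hence $a(\int\theta p)\le\int\theta\,dm$.

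Integrate this inequality over the translates of $\theta$, and let $\theta$ approach a Dirac mass. We get $\int a(p)\le m(\RR^d)\le\int f\cdot p$. Therefore
\[
\int f\cdot p\le\int\big(2f\cdot p-a(p)\big)\le Q(f),
\]
because gradients of test functions are dense among curl-free fields in $L^2$.
\end{proof}

\subsection{Corrected test functions}

\begin{prop}\label{test}
Let $g\in C_c^\infty(\RR^d)$. There are bounded fields $v=v^\eps$, on boxes of size $O(1/\eps)$, such that $\E|\nabla_ev|\le C\eps^{d/2}$ and
\[
\sup_x\E\big(\eps^{1-d/2}v_x-g(\eps x)\big)^2\to0,\qquad\delta(v)-F_\eps(a\nabla g)\to0\ \text{ in }L^2 .
\]
For every $f$, moreover, $v\cdot DF_\eps(f)\to\int f\cdot\nabla g$ in $L^2$.
\end{prop}

\begin{proof}
Let $\chi\in C_c^\infty(\RR^d;[0,1])$ equal $1$ near the support of $g$. Let $\Lambda$ be a box of size $O(1/\eps)$ that contains the support of $\chi(\eps\,\cdot)$ well inside it. Put $\kappa=\chi(\eps\,\cdot)^\flat$, with $\lambda=C\eps$. Then $0\le\kappa(x)\le\chi(\eps x)$.

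Let $Z\colon\ZZ^d\to\RR^d$ be the primitive of $\xi=(\xi^1,\dots,\xi^d)$, normalized so that $Z(x)-x$ has average zero over $\Lambda$. The mean ergodic theorem along coordinate lines gives $\sup_{x\in\Lambda}\eps\,\E|Z(x)-x|\to0$. Moreover $\partial_yZ(x)=A_{x,y}-\bar A_y$, where $A=(A^1,\dots,A^d)$ and $\bar A_y$ is the average of $A_{z,y}$ over $z\in\Lambda$. Since $\sum_y\E[A_{x,y}\cdot A_{z,y}]\to0$ as $|x-z|\to\infty$, we have $\E\sum_y|\bar A_y|^2\to0$. Define
\[
v_x=\eps^{d/2-1}\kappa(x)\,g(\eps Z(x)).
\]
The first two estimates follow from these facts and \eqref{flat}. The last assertion follows from $\partial_xF_\eps(f)=\eps^{d/2+1}(-\dv f(\eps x)+O(\eps))$.

We next show that $\limsup\cE(v)\le\int a(\nabla g)$. For $e=(x,x')$,
\begin{align*}
\eps^{-d/2}\partial_yv_x&=\kappa(x)\,\nabla g(\eps Z(x))\cdot(A_{x,y}-\bar A_y)+g(\eps Z(x))\,\eps^{-1}\partial_y\kappa(x),\\
\eps^{-d/2}\nabla_ev&=\kappa(x')\,\bar g_e\cdot\xi_e+g(\eps Z(x))\,\eps^{-1}\nabla_e\kappa,
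\end{align*}
where $\bar g_e$ is the average of $\nabla g$ between $\eps Z(x)$ and $\eps Z(x')$. In particular $\nabla_ev$ vanishes at the hard walls of $e$, and $\eps^{-d}\en(x)$ is bounded.

Let $\eps x\to X\in\RR^d$, and translate $x$ to the origin. Then $\eps Z(x)\to X$ in probability, and its derivative along the fiber of $\phi(x)$ is $O(\eps)$ in $L^2$. Along a subsequence, $\eps Z(x)\to X$ therefore holds locally uniformly on almost every fiber. In the same sense, $\kappa(x)$ and $\kappa(x')$ tend to $\chi(X)$. This allows us to use dominated convergence for the measures defining $\cV_e$, even when they are singular with respect to $\mu$.

The first terms in the two lines converge, in the corresponding norms, to $\nabla g(X)\cdot A_{x,y}$ and $\nabla g(X)\cdot\xi_e$. The second terms are dominated by \eqref{flat}, and they tend to zero. Indeed, either $X$ is outside the support of $g$, or $\kappa(x)=\kappa(x')=1$ on the whole fiber with probability tending to one. Thus $\limsup\eps^{-d}\en(x)\le a(\nabla g(X))$, and we sum over $x$.

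Finally, let $F=F_\eps(a\nabla g)$ and $q=\int a(\nabla g)=Q(a\nabla g)$. By Lemma \ref{ibp}, $\E[F\delta(v)]=\E[v\cdot DF]\to q$ and $\limsup\E\delta(v)^2\le q$. By Proposition \ref{upper}, $\limsup\E F^2\le q$. Hence $\E(F-\delta(v))^2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
First let $F=F_\eps(a\nabla g)$, and keep the notation $q$ and $v$. Let $Y$ be a smooth function of finitely many gradients, bounded together with its derivatives. Then $\E|v\cdot DY|=O(\eps^{d/2})$. By Proposition \ref{test} and Lemma \ref{ibp}, locally uniformly in $t$,
\[
\E[YFe^{itF}]=\E[v\cdot D(Ye^{itF})]+o(1)=itq\,\E[Ye^{itF}]+o(1).
\]
This is Stein's equation, and it gives $\E[Ye^{itF}]\to e^{-qt^2/2}\,\E Y$.

For general $f$, we can choose $g$ with $Q(f-a\nabla g)$ arbitrarily small, and Proposition \ref{upper} controls the difference. By density in $Y$, we obtain
\begin{equation}\label{stable}
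\E[Ye^{iF_\eps(f)}]\to e^{-Q(f)/2}\,\E Y\qquad\text{for all }Y\in L^1(\mu).
\end{equation}
The moments converge by (i) and log-concavity.
\end{proof}

\section{Convergence of the Langevin dynamics}\label{s:dyn}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $P_t$ be the semigroup of the dynamics in $\Lambda_\eps$, acting on $L^2(\mu)$. Its form domain consists of regular functions (see \cite{ASZ} for diffusions with convex potentials). Let $(f_t)_{t\le T}$ be a smooth family of vector fields supported in a fixed ball, and let $g_t=-\dv f_t$. Put
\[
G_t=\exp\Big(iF_\eps(f_t)-\tfrac12\int_0^t\|g_s\|_2^2\,ds\Big),\qquad H_t=G_t-P_{t/\eps^2}G_0 .
\]

Fix $t$, and let $v$ be the field of Proposition \ref{test} for $g_t$. Then $\eps^{-2}DF_\eps(f_t)=v+r$, with $\E|r|^2=o(\eps^{-2})$. For $H$ in the form domain, Lemma \ref{ibp} applied to $G_t\bar H$ gives
\[
\eps^{-2}\cD(G_t,H)=\tfrac12\E\big[G_t\bar H\,\big(i\delta(v)+v\cdot DF_\eps(f_t)\big)\big]+\tfrac i2\E[G_t\,r\cdot D\bar H].
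\]
By Proposition \ref{test}, $v\cdot DF_\eps(f_t)\to\|g_t\|_2^2$ and $\delta(v)-F_\eps(a\nabla g_t)\to0$ in $L^2$. Therefore
\[
\E[\bar H\partial_tG_t]+\eps^{-2}\cD(G_t,H)=i\,\E\big[G_t\bar H\,F_\eps(\partial_tf_t+\tfrac12a\nabla g_t)\big]+o(1)\big(\|H\|_2+\eps^{-1}\cD(H)^{1/2}\big).
\]
The factor $o(1)$ is bounded uniformly in $t$ and tends to zero for each $t$. Take $H=H_t$, and subtract the equation satisfied by $P_{t/\eps^2}G_0$. The term in $\cD(H_t)^{1/2}$ is absorbed by the left side. Gronwall's lemma and Proposition \ref{upper} then give
\[
\limsup_{\eps\to0}\|H_T\|_2^2\le C_T\int_0^TQ\big(\partial_tf_t+\tfrac12a\nabla g_t\big)\,dt .
\]

If $f_t$ is the solution of $\partial_tf=\frac12\dv(a\nabla)f$, componentwise, with $f_0=f$, then $\partial_tf_t+\frac12a\nabla g_t$ has zero divergence and the integrand vanishes. Multiplying this solution by a wide cutoff makes it compactly supported, and leaves the integral arbitrarily small. So, up to an arbitrarily small error in $L^2$, the operator $P_{T/\eps^2}$ acts on $e^{iF_\eps(f)}$ as the semigroup of the stochastic heat equation acts on $e^{i\langle\nabla\Phi,f\rangle}$.

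Apply this to a product of such exponentials at finitely many times, starting from the last time and using the Markov property. Then use \eqref{stable} at time zero, with $Y$ the initial density, which we may assume bounded. This gives the convergence of the joint characteristic functions.
\end{proof}

\section{The dynamical bead model}\label{s:beads}

Let $\gamma\in(-1,1)$ and $\beta=\sqrt{1-\gamma^2}$. Boutillier's measure $\PP_\gamma$ is an ergodic Gibbs measure on bead configurations, with density $1/\pi$ on each thread. It is determinantal \cite[Theorem 2]{Bou}, with kernel
\[
J(l,y)=\int_{-1}^1e^{-iyt}(\gamma+i\beta t)^l\frac{dt}{2\pi}\quad(l\ge0),\qquad J(l,y)=-\int_{|t|>1}e^{-iyt}(\gamma+i\beta t)^l\frac{dt}{2\pi}\quad(l<0).
\]
In the \emph{dynamical bead model}, the beads perform standard Brownian motions and are reflected on their neighbors. It is constructed in \cite{CGT}, starting from $\PP_\gamma$, as the almost sure limit of finite systems in which the beads with labels outside a large set are frozen. For $f\in C_c^\infty(\RR^2)$, let
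\[
N_\eps(f,t)=\eps\sum_{\text{beads }(l,y)\text{ at time }t/\eps^2}f(\eps l,\eps y)-\frac1{\pi\eps}\int f .
\]
Up to a negligible error in the centering, this is the rescaled fluctuation of the height function that counts beads, tested against $-\partial_yf$.

\begin{thm}\label{beads}
The finite dimensional distributions of $N_\eps(f,t)$ converge to those of $-\langle\mathsf H_t,\partial_yf\rangle$, where $\mathsf H$ is the stationary solution of
\[
\partial_t\mathsf H=\tfrac12\dv(b\nabla\mathsf H)+\frac1{\sqrt\pi}\dot W,\qquad b=\begin{pmatrix}1/\beta^2&\gamma/\beta\\ \gamma/\beta&1\end{pmatrix}
\]
in the coordinates $(l,y)$.
\end{thm}

This is the equation conjectured in \cite{CGT}, with mobility $1/2\pi$ and surface tension Hessian $\pi b$.

\subsection{The bead measure is a pure phase}

Let $\mu$ be the law of the labeled configuration seen from a typical bead, that is, the Palm measure of $\PP_\gamma$. It is a Gibbs measure for the bead potential, invariant and ergodic under shifts of the labels. Its slope satisfies $u_1,u_2>0$ and $u_1+u_2=\pi$. The kernel $J$ is bounded for $|l|\le1$, so $\PP(\eta_e<t)\le Ct$ and $\E|\log\eta_e|<\infty$.

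\begin{lem}
The measure $\mu$ is tail trivial.
\end{lem}

\begin{proof}
By Sheffield's theorem, it suffices to show that the specific entropy of $\mu$ is at least that of $\mu_u$, which we call $\mathsf s$. Let $B$ be a box of side $R$. Let $\mathsf Z$ be the volume of the set of increasing configurations in $B$ that are compatible with the exterior of $\phi\sim\mu$. Let $m(x)$ be the smallest gradient at $x$. As in Lemma \ref{dens}, the entropy of the boundary values is at least $CR\,\E\log m(0)$ or $-CR$. So it is enough to prove that $\E\log\mathsf Z\ge|B|(\mathsf s-o(1))$.

Fix small $\delta,\theta>0$. By the ergodic theorem and monotonicity, a sample of $\mu$ or of $\mu_u$ stays within $\delta R$ of $u\cdot x$ on $B$ and its boundary, with probability tending to one. Let $B'$ consist of the sites of $B$ at distance at least $C\delta R$ from the boundary. Let $\mathcal T$ be the set of increasing functions on $B'$ that are within $\delta R$ of $u\cdot x$. Under $\mu_u$, the complement of $\mathcal T$ has probability $o(1)$, and it carries entropy at most $o(|B|)$ because the gradients are integrable. Hence $\log\operatorname{vol}\mathcal T\ge|B'|(\mathsf s-o(1))$.

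Suppose $\phi$ is within $\delta R$ of the plane. Since $u_1,u_2>0$, each $\psi\in\mathcal T$ extends to a nondecreasing function on $B$ with the same exterior as $\phi$. Let $\phi'$ equal $\phi$ on $B'$ and outside $B$, and satisfy $|\phi'(x)-\phi(x)|<m(x)/2$ on $B\setminus B'$. Then $\theta\phi'+(1-\theta)\psi$ is admissible. By Fubini's theorem,
\[
\mathsf Z\ge(1-\theta)^{|B'|}\operatorname{vol}\mathcal T\prod_{x\in B\setminus B'}\theta\,m(x).
\]
In all cases $\mathsf Z\ge\prod_{x\in B}m(x)$. As $\log m(0)$ is integrable, the result follows by letting $R\to\infty$, then $\delta\to0$, then $\theta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{beads}}

It suffices to consider finite systems on arbitrary sets $\Lambda_\eps$ as in Theorem \ref{main}(iii). Under $\PP_\gamma$, give the label $(0,0)$ to the first bead above the origin. The gradients then have a density with respect to $\mu$, proportional to the gap below that bead, and $\phi(0)$ lies between $0$ and this gap.

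Write $\phi_t(x)=u\cdot x+\chi_t(x)$, and work first under $\mu$ with $\phi_0(0)=0$. By Theorem \ref{main}(i), $\|\chi_0(x)\|_p^2\le C_p\log(1/\eps)$ for $|x|\le K/\eps$. Let $G$ be a smooth average of the heights at scale $1/\eps$. By reversibility, its increment over a time $t/\eps^2$ has second moment at most $2t\eps^{-2}\cD(G)\le Ct$. By stationarity of the gradients, we get $\E\chi_{t/\eps^2}(x)^2\le C\log(1/\eps)$ for $|x|\le K/\eps$.

Beads are ordered along each thread, and only $O(1/\eps)$ threads meet the support of $f$. So, with probability tending to one, only labels with $|x|\le K/\eps$ contribute to $N_\eps$, for a large fixed $K$. Let $\mathsf A(i,j)=(i-j,u_1i+u_2j)$, a linear map of determinant $\pi$. Riemann sums of smooth functions converge faster than any power of $\eps$, so Taylor's formula gives
\[
N_\eps(f,t)=\eps^2\sum_x(\partial_yf)(\eps\mathsf Ax)\,\chi_{t/\eps^2}(x)+o(1)=F_\eps(\tilde f)\big|_{t/\eps^2}+o(1)
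\]
in probability. Here $\tilde f$ is a compactly supported field with $-\dv\tilde f=(\partial_yf)\circ\mathsf A$. The expansion remains true under $\PP_\gamma$, by absolute continuity. Theorem \ref{main}(iii) now gives the stated limit, with $\mathsf H=-\pi^{-1}\Phi\circ\mathsf A^{-1}$ and $b=\mathsf Aa\mathsf A^{T}$.

It remains to compute $b$. At time zero the expansion also holds in $L^2$. Indeed, the exceptional event has probability smaller than any power of $\eps$, and the number of beads in a box has polynomially bounded moments. So the covariances of the $N_\eps(f,0)$ converge.

Let $\zeta=\gamma+i\beta$ and $w=y-l\beta\bar\zeta$. For $|l|\to\infty$ and $|y|\le C|l|$, the integrals defining $J$ are dominated by the points $t=\pm1$, and integration by parts gives
\[
J(l,y)=\frac1\pi\operatorname{Re}\frac{i\,e^{-iy}\zeta^l}{w}+O(l^{-2}).
\]
The truncated two-point function is therefore
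\[
-J(l,y)J(-l,-y)=-\frac1{2\pi^2}\operatorname{Re}\frac1{w^2}+O(|l|^{-3}),
\]
up to a term that oscillates like $e^{\pm2iy}$ and disappears against test functions.

On the other hand, $\mathsf H_0$ has covariance $-(2\pi^2\sqrt{\det b})^{-1}\log|y-lw_0|$, where $|y-lw_0|^2$ is proportional to the quadratic form of $b^{-1}$. So $\partial_y\mathsf H_0$ has covariance $-(2\pi^2\sqrt{\det b})^{-1}\operatorname{Re}(y-lw_0)^{-2}$. Comparing the two expressions, for test functions carried by disjoint sets of threads, gives $\det b=1$ and $w_0\in\{\beta\zeta,\beta\bar\zeta\}$. Thus $b^{-1}$ is proportional to $y^2-2\gamma\beta\,ly+\beta^2l^2$, which yields the matrix in the statement. \qed

\subsection{Comments}

The determinantal formula served only to check that the bead measure is a pure phase with good moments, and to evaluate $b$. For a general potential, $a$ is given by the variational problem of Section \ref{s:gff}. We expect it to be the Hessian of the surface tension at $u$, as it is for uniformly convex potentials \cite{AW}, but we have not proved this. Our argument gives no rate of convergence. It uses in an essential way that the heights are real-valued.

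\end{document}
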